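\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Haar}{\mathsf H}

\begin{document}

\title{Capacity-Preserving Homeomorphisms Need Not Preserve Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all large $n$ there is a compactly supported homeomorphism of $\R^{2n}$ which preserves the Viterbo capacity of every open set and maps a Cantor set of measure zero onto a set of positive measure. Moreover, it preserves the spectral invariants of all continuous Hamiltonians and the spectral distances between them. For this capacity, we thus answer the question whether capacity-preserving homeomorphisms preserve measure, and we show that they need not be $C^0$-limits of symplectic maps, even locally. The main ingredients are a one-sided Hofer estimate comparing Hamiltonians supported at different scales, which uses the high dimension, and a nested construction driven by this estimate.
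\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and background}
This paper asks whether the spectral invariants behind $C^0$-symplectic rigidity can detect volume. We construct a homeomorphism which shows that in high dimensions they cannot.

By the Eliashberg--Gromov theorem, a diffeomorphism that is a $C^0$-limit of symplectomorphisms is symplectic. The proof of Ekeland--Hofer \cite{EH} rests on two facts: such limits preserve capacities, and a capacity-preserving map is symplectic or anti-symplectic wherever it is differentiable. This leaves two notions of symplectic homeomorphism, namely local $C^0$-limits of symplectic embeddings and homeomorphisms preserving a normalized capacity. The former preserve Lebesgue measure. Whether the latter do is an old question; see \cite{EH} and \cite[Section 2.2]{HZ}. The answer is yes for bi-Lipschitz maps. By the Vitali covering theorem, it is also yes in dimension two and for the Gromov width. The comparison of the two notions is recorded as unresolved by Cristofaro-Gardiner--Zhang \cite{CZ}.

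Much of the modern theory passes through spectral invariants or their sheaf-theoretic counterparts. Examples are the coisotropic rigidity theorem of Humili\`ere--Leclercq--Seyfaddini \cite{HLS} and the work of Guillermou--Viterbo \cite{GV} and Asano--Ike \cite{AI} on completions. In contact topology, Asano--Ike--Kuo--Li \cite{AIKL} deduce the rigidity of coisotropics and of Maslov data in cosphere bundles from the $C^0$-continuity of the interleaving distance. All these works go from $C^0$-limits to maps compatible with the invariants. We address the converse, for the spectral invariants of $\R^{2n}$.

On the flexible side, Buhovsky--Opshtein \cite{BO} and Buhovsky--Humili\`ere--Seyfaddini \cite{BHS} built exotic symplectic homeomorphisms as infinite compositions of maps with thin supports. Their limits are uniform and so preserve volume. We also use an infinite composition, but it converges only outside a thin set, and on that set volume is created.

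\subsection{Main results and applications}
Let $c(H)=c(\varphi_H)$ be Viterbo's spectral invariant of a compactly supported Hamiltonian $H\colon[0,1]\times\R^{2n}\to\R$ with time-one map $\varphi_H$. We only use the following properties \cite{Vi}:
\begin{enumerate}
\item[(V1)] $0\le c(H)\le\sup H$;
\item[(V2)] $c(\varphi\psi)\le c(\varphi)+c(\psi)$;
\item[(V3)] $c(H\circ\phi)=c(H)$ for every symplectomorphism $\phi$ of $\R^{2n}$;
\item[(V4)] $c(H)\le\sup K-\inf K$ if $\varphi_K$ displaces the support of $H$.
\end{enumerate}
The Viterbo capacity of an open set $U$ is the supremum $c(U)$ of $c(H)$ over all $H$ supported in $U$. It is a normalized symplectic capacity.

\begin{theorem}\label{thm:main}
There is $n_0$ such that for every $n\ge n_0$ there are a compactly supported homeomorphism $u$ of $\R^{2n}$ and a Cantor set $C\subset\R^{2n}$ with
\[
c(u(U))=c(U)\ \text{ for every open }U\subseteq\R^{2n},\qquad \vol C=0,\qquad \vol u(C)>0.
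\]
\end{theorem}

Our second result shows that $u$ preserves much more than a capacity. Put $c(H,K)=c(\varphi_K^{-1}\varphi_H)$, so that Viterbo's distance is $c(H,K)+c(K,H)$. By (V1) and (V2),
\begin{equation}\label{eq:c}
0\le c(H,K)\le\sup(H-K),\qquad c(H,K)\le c(H,H')+c(H',K).
\end{equation}
Hence $c(\cdot,\cdot)$ extends by continuity to compactly supported continuous Hamiltonians, as in \cite{Hu}.

\begin{theorem}\label{thm:spectral}
The homeomorphism in Theorem \ref{thm:main} can be chosen so that
\[
c(H\circ u,K\circ u)=c(H,K)
\]
for all compactly supported continuous Hamiltonians $H$ and $K$.
\end{theorem}

\begin{corollary}\label{cor:measure}
For $n\ge n_0$, there are homeomorphisms of $\R^{2n}$ that preserve the Viterbo capacity and are not locally $C^0$-limits of symplectic or anti-symplectic embeddings. No non-zero Radon measure is invariant under all homeomorphisms preserving this capacity.
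\end{corollary}

\begin{remark}
The same $u$ works for every invariant satisfying (V1)--(V4). It cannot preserve the Gromov width, so the notion of a capacity-preserving homeomorphism depends on the capacity. We make no claim about the Hofer--Zehnder or cylindrical capacities. The number $n_0$ is large, and we have not tried to optimize it.
\end{remark}

We now describe the techniques. Section \ref{sec:hofer} introduces a pseudo-distance $d$ between Hamiltonians. It measures the upper and lower halves of the Hofer distance separately, in families. A function is called $e$-fine if its support consists of two parts, each displaceable with energy $e$. Our technical theorem says that $d$ cannot tell small scales apart, however different they are.

\begin{theorem}\label{thm:scale}
Let $n\ge n_0$, let $B\subset\R^{2n-4}$ and $D\subset\R^2$ be open boxes, let $0\le f\in C_c^\infty(B)$, and let $T,\delta>0$. There is $e>0$ such that
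\[
d_{B\times D}(f\otimes g,f\otimes g')\le\delta
\]
for all $e$-fine $g,g'\in C_c^\infty(D)$ with values in $[0,T]$ and $\int g=\int g'$.
\end{theorem}

On surfaces, link spectral invariants do distinguish scales \cite{CHMSS,PS}, and they underlie the topological invariance of helicity in dimension three \cite{ES}. The dimension enters our proof as follows. A commutator supported in a displaceable tube has small Hofer norm, by the trick of Sikorav and Eliashberg--Polterovich \cite{Si,EP93}. This bound does not depend on the dimension, while a single commutator can act in all the remaining directions at once. Exchanging displacement energy for commutators is suggested by Guth's embedding of a punctured torus \cite{Gu}. Comparisons of Hamiltonians by commutators also drive the recent solution of the ball packing problem in dimensions at least six \cite{OAI}; we use no result from that work. The order we use is a parametric form of that of Eliashberg--Polterovich \cite{EP00}.

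Finally, $u$ is built from a homeomorphism that inflates a thin slab and pushes the surplus volume along a tube. Theorem \ref{thm:scale} lets us replace the slab by many smaller slabs with thinner tubes, at the cost of a smooth symplectomorphism. We iterate this replacement in Section \ref{sec:construction}.

\section{One-Sided Hofer Distances}\label{sec:hofer}

In this section we define $d$ and prove two lemmas about it that hold in every dimension.

\subsection{Paths and commutators}
Our conventions are $\iota_{X_H}\omega=dH$, $\{u,v\}=du(X_v)$ and $[a,b]=aba^{-1}b^{-1}$. The isotopies $\varphi_H^t\varphi_K^t$ and $(\varphi_K^t)^{-1}\varphi_H^t$ are generated by $H+K\circ(\varphi_H^t)^{-1}$ and $(H-K)\circ\varphi_K^t$. We write $f\otimes g$ for the product of functions on two different factors.

\begin{definition}
A \emph{path} on an open symplectic manifold $X$ is a smooth family $\gamma=(\gamma_s)_{s\in[0,1]}$ of Hamiltonian diffeomorphisms with $\gamma_0=\id$. A \emph{lift} of $\gamma$ is a smooth family of time-dependent Hamiltonians $K_s$, supported in one compact set, with $K_0=0$ and $\varphi_{K_s}=\gamma_s$. Let $\ell(\gamma)$ be the infimum of $\sup K$ over all lifts $K$. Write $\gamma\le\gamma'$ if $\gamma'^{-1}\gamma$ has a non-positive lift. For autonomous $F,F'$, put
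\[
\ell(F)=\ell(s\mapsto\varphi_F^s),\qquad
d_X(F,F')=\max\{\ell(s\mapsto\varphi_F^{-s}\varphi_{F'}^s),\ \ell(s\mapsto\varphi_{F'}^{-s}\varphi_F^s)\}.
\]
\end{definition}

Paths are multiplied pointwise. By the formulas above, $\le$ is a preorder compatible with products, $\ell$ is monotone and subadditive, and $d_X$ satisfies the triangle inequality. If $H_s\le H'_s$ and $H_0=H_0'=0$, then $(\varphi_{H_s})\le(\varphi_{H'_s})$.

We use two facts on commutators. If $\psi a\psi^{-1}$ commutes with $b$, then
\begin{equation}\label{eq:trick}
[a,b]=[[a,\psi],b]=(a\psi a^{-1})\,\psi^{-1}\,(b\psi b^{-1})\,\big((ba)\psi^{-1}(ba)^{-1}\big).
\end{equation}
For autonomous $u,v$, the isotopy $[\varphi_u^t,\varphi_v^t]$ is generated by
\begin{equation}\label{eq:E}
tE_t=u+v\circ\varphi_u^{-t}-u\circ(\varphi_u^t\varphi_v^t\varphi_u^{-t})^{-1}-v\circ[\varphi_u^t,\varphi_v^t]^{-1}.
\end{equation}
Here $E_t$ is smooth in $t$ and has mean zero, and $E_0=2\{u,v\}$.

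\begin{lemma}\label{lem:turn}
Let $Q\subset\R^2$ be an open rectangle of aspect ratio at most $3$, and let $Z\subset Q$ be a compact set avoiding the centre. There is $h\in C_c^\infty(Q)$ with $0\le h\le\frac12\vol Q$ and $|dh|\le C(\vol Q)^{1/2}$, for a universal $C$, such that $\varphi_h$ is the point reflection of $Q$ on $Z$.
\end{lemma}
\begin{proof}
Centre $Q$ at $0$. Take a smooth symmetric convex body $K\subset Q$ whose interior contains $Z$ and $\frac12Q$, and let $I=\vol(K)\|\cdot\|_K^2$. Away from $0$ the flow of $I$ has period one, and by symmetry its half-period map is $-\id$. Take $h=\beta(I)$, where $-\frac12\le\beta'\le0$, $\beta'=-\frac12$ near $I(Z)$, $\beta$ is constant near $0$, and $\beta=0$ near $[\vol K,\infty)$.
\end{proof}

\subsection{Fine functions}
\begin{definition}
A function in $C_c^\infty(X)$ is \emph{$e$-fine} if it is a sum of two functions with disjoint supports, each of which is displaced by $\varphi_h$ for some $h\in C_c^\infty(X)$ with $|h|\le e$.
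\end{definition}

For example, let a function be supported in the interiors of squares of area $e$ which are grouped into dominoes. By Lemma \ref{lem:turn} it is $e$-fine. The next lemma says that a fine factor makes the other factor irrelevant.

\begin{lemma}\label{lem:tube}
Let $X,Y$ be open boxes, let $f,f'\in C_c^\infty(Y)$ have the same integral, and let $T,\delta>0$. There is $e>0$ such that $d_{X\times Y}(g\otimes f,g\otimes f')\le\delta$ for every $e$-fine $g$ on $X$ with $|g|\le T$.
\end{lemma}
\begin{proof}
Compare $f$ and $f'$ with a third function of the same integral whose support is disjoint from theirs. This reduces the problem to bounding $\ell(g\otimes f)$ when $\int f=0$. Splitting $g$ in two, we may assume that $\varphi_h$ displaces $\supp g$ and $|h|\le e$. Choose $\tilde g$ equal to $1$ near $\supp g$, with support also displaced by $\varphi_h$. Since $f$ is the divergence of a compactly supported vector field, $f=\sum_{i=1}^N\{u_i,v_i\}$ with $u_i,v_i\in C_c^\infty(Y)$. Put
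\[
a_i=\varphi^t_{sg\otimes u_i},\qquad b_i=\varphi^t_{\tilde g\otimes v_i},\qquad c_{s,t}=\prod\nolimits_i[a_i,b_i].
\]

These flows preserve $g$. Over $\supp g$ they act on $Y$ by $\varphi_{u_i}^{stg}$ and $\varphi_{v_i}^t$, and elsewhere the commutators are trivial. So $t\mapsto c_{s,t}$ is generated by $2ts\,g\otimes f+O(t^2)$, with a constant depending only on $T$ and the $u_i,v_i$. Hence, for fixed $t$,
\[
\ell\big(s\mapsto c_{s,t}^{-1}\varphi^{t^2}_{sg\otimes f}\big)=O(t^3).
\]

Let $\psi^\theta$ be the flow of $h\otimes\zeta$, where the cut-off $\zeta$ equals $1$ near the supports of all $u_i,v_i$. By \eqref{eq:trick}, the isotopy $\theta\mapsto[[a_i,\psi^\theta],b_i]$ ends at $[a_i,b_i]$. Its Hamiltonian is at most $4e$, and it is constant when $s=0$. Thus $\ell(s\mapsto c_{s,t})\le4Ne$. Taking $t=k^{-1/2}$ and $k$-th powers gives $\ell(g\otimes f)\le4Nke+O(k^{-1/2})$. Choose $k$ large and then $e$ small.
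\end{proof}

\subsection{Suspensions with small displacement}
Write $\R^{2n}=\R^{2n-2}_z\times\R_y\times\R_x$ with the form $\omega_z+dx\wedge dy$. We call $x$ the \emph{height} and let $\tau$ be the unit translation in $x$. Regard a compactly supported function $H(y,z)$ as a Hamiltonian with time $y$, whose flow $\varphi_H^y$ is the identity for $y\ll0$. Its suspension
\[
\Psi_H(z,y,x)=\big(\varphi_H^y(z),\,y,\,x+H(y,\varphi_H^y(z))\big)
\]
is a symplectomorphism.

The isotopies of $\R^{2n}$ below are the identity for $y\ll0$ and for $z$ outside a compact set. We generate them by Hamiltonians vanishing there. If two such isotopies agree for large $y$, so do their Hamiltonians, and patching the Hamiltonians with cut-offs does not change the isotopy there.

\begin{lemma}\label{lem:suspend}
Given a compact interval $I^*$ and $\eta>0$, there is $\delta^*>0$ with the following property. Let $\gamma$ be a path on an open box $X\subset\R^{2n-2}$ with $\ell(\gamma),\ell(\gamma^{-1})<\delta^*$. Then there is a symplectic isotopy $\epsilon_s$ of $\R^{2n}$, starting at the identity, such that:
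\begin{enumerate}
\item $\epsilon_s=\id$ for $y$ to the left of $I^*$ and for $z$ outside a compact subset of $X$;
\item $\epsilon_s=\gamma_s\times\id$ for $y$ to the right of $I^*$;
\item $\epsilon_s$ commutes with $\tau$ and changes heights by at most $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $p\le\eta/2$ with $1/p$ an integer, and put $\delta=p/8$ and $\delta^*=\delta|I^*|/2$. Reparametrizing time, we get lifts $K_s\le\delta$ and $H_s\ge-\delta$ of $\gamma$ supported in $y\in I^*$.

The isotopy $\Xi_s=\Psi_{H_s}\Psi_{K_s}^{-1}$ is the identity for $y\notin I^*$, and it keeps the image of $\{x\ge2\delta\}$ inside $\{x\ge0\}$. Cutting off its Hamiltonian by a function of $x$, we obtain an isotopy $\Theta_s$ equal to the identity on $\{x\le-2\delta\}$ and to $\Xi_s$ on $\{x\ge2\delta\}$. The hypersurface $\Psi_{H_s}\{x=0\}$ misses $\{x\le-2\delta\}$ because $H_s\ge-\delta$. It misses $\Xi_s\{x\ge2\delta\}$ because $K_s\le\delta$. Therefore $e_s=\Theta_s^{-1}\Psi_{H_s}$ maps $\{x=0\}$ into $\{|x|<2\delta\}$, and it satisfies (1) and (2).

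Let $G_s$ generate $e_s$. Take a partition of unity $\beta(x-jp)$, $j\in\mathbb Z$, with $\beta$ compactly supported and equal to $1$ on $[-3\delta,3\delta]$. Let $\epsilon_s$ be generated by $\sum_j\beta(x-jp)G_s(z,y,x-jp)$. It satisfies (1) and (2) and is $p$-periodic. On each hyperplane $\{x=jp\}$ it agrees with a translate of $e_s$. It maps the slab between two consecutive hyperplanes to the region between their images, so it changes heights by at most $p+2\delta\le\eta$.
\end{proof}

\section{Hofer Distances and Change of Scale}\label{sec:scale}

In this section we prove Theorem \ref{thm:scale}. We first work on a torus (Theorem \ref{thm:torus}) and then move the result into a box.

Let $\T=\R^2/\mathbb Z^2$ and $N=\T^m$, with coordinates $z_1,\dots,z_m\in\T$. Let $\Pi\to N$ be a circle bundle with a connection form $\alpha$ such that $d\alpha=\omega$. Give $V=\Pi\times(1,2)_r$ the form $d(r\alpha)$. For a Hamiltonian $H$ on $N$, we now let $\varphi_H^t$ denote the flow of $rH$ on $V$. It preserves $r$ and covers the flow on $N$, and it remembers additive constants. The definitions and formulas of Section 2.1 apply to these flows, with all bounds imposed on the functions on $N$.

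\subsection{Dyadic cut-offs}
The unit square is the \emph{cell} of level $0$. Each cell $Q$ of level $l$ is cut into two halves $Q',Q''$ of level $l+1$, by vertical and horizontal cuts alternately. Let $\pi_l\colon\T\to\T$ be the linear covering that maps each cell of level $l$ onto the unit square. It multiplies area by $2^l$.

Fix a maximal level $J$ and a margin $\mu>0$, always sufficiently small in terms of $J$. No constant below depends on $J$ or $\mu$. For a cell $Q$ of level $l\le J$, choose $\chi_Q\colon\T\to[0,1]$ supported in $Q$. We require that it vanish within distance $(2l+1)\mu$ of $\partial Q$ and equal $1$ at the points of $Q$ at distance at least $(2l+2)\mu$ from $\partial Q$. We take these functions centrally symmetric, and translates of each other within each level. Then $\chi_Q=1$ near the supports of $\chi_{Q'}$ and $\chi_{Q''}$.

Let $\chi_l$ be the sum of the $\chi_Q$ of level $l$, and put $\chi_{-1}=1$ and $\chi_{J+1}=0$. Define
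\[
w_l=\chi_l-\chi_{l+1}\quad(-1\le l\le J),\qquad \Omega_k=\sum\nolimits_{l=k}^J2^{-(l-k)/2}w_l.
\]
The $w_l$ form a partition of unity.

Let $\cA$ be the algebra of smooth functions of the finitely many $\chi_Q(z_i)$. Its elements Poisson commute, so $\ell$ is subadditive and monotone on $\cA$. A \emph{Haar function of level $\ge k$} is a sum of terms $A\cdot(\chi_{Q'}-\chi_{Q''})(z_i)$, where $Q$ has level in $[k,J)$ and $A\in\cA$ does not depend on $z_i$.

For $l<J$, apply Lemma \ref{lem:turn} inside $\{\chi_Q=1\}$, in the same way in each cell $Q$ of level $l$. We get a function $h_l$ on $\T$ with
\[
0\le h_l\le2^{-l-1},\qquad |dh_l|\le C2^{-l/2},\qquad h_l\chi_l=h_l,
\]
whose time-one map exchanges $\chi_{Q'}$ and $\chi_{Q''}$ for each such $Q$.

\begin{lemma}\label{lem:haar}
Every Haar function $f$ of level $\ge k$ satisfies $\ell(f)\le m2^{-k}$.
\end{lemma}
\begin{proof}
The terms with given $i$ and given level $l$ add up to $\Phi-\Phi\circ\psi^1$, where $\Phi\in\cA$ and $\psi^t$ is the flow of $h_l(z_i)$. The isotopies $t\mapsto\varphi_\Phi^s\psi^{-t}\varphi_\Phi^{-s}\psi^t$ give a lift of the corresponding path, bounded above by $\max h_l\le2^{-l-1}$. Now sum over $i$ and $l\ge k$.
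\end{proof}

\begin{lemma}\label{lem:sandwich}
Let $f\colon\T\to\R$ have mean $\bar f$ on each cell of level $k$, and oscillation at most $\Lambda2^{-(l-k)/2}$ on each cell of level $l\ge k$. Let $f_Q$ be its mean on $Q$, and put
\[
\Haar f=\sum\nolimits_Q\tfrac12(f_{Q'}-f_{Q''})(\chi_{Q'}-\chi_{Q''}),
\]
summed over the cells of levels in $[k,J)$. Then $|f\chi_k-\bar f\chi_k-\Haar f|\le\Lambda\Omega_k$.
\end{lemma}
\begin{proof}
Put $w_Q=\chi_Q-\chi_{Q'}-\chi_{Q''}\ge0$, with $w_Q=\chi_Q$ at level $J$. Summing over the levels in $[k,J]$, we have $\chi_k=\sum w_Q$ and $\bar f\chi_k+\Haar f=\sum f_Qw_Q$. So the difference is $\sum(f-f_Q)w_Q$, and $w_Q$ is supported in $Q$.
\end{proof}

\subsection{The commutator inequality}
The following lemma repeats an inequality any number of times without accumulating errors.

\begin{lemma}\label{lem:iterate}
Let $f_s\in\cA$ be a smooth family with $f_0=0$, $|f_s|\le\delta$ and $(\varphi_{f_s})\le(\id)$. Then $\ell(Tf_1)\le2\delta$ for all $T\ge0$.
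\end{lemma}
\begin{proof}
Let $K_s\le0$ be a lift of $(\varphi_{f_s})$. Reparametrize so that both families are constant near $s=0$ and $s=1$. For an integer $j\ge0$ and $s\in[0,1]$, consider the isotopy
\[
t\mapsto(\varphi_{K_1}^t)^j\,\varphi_{K_s}^t\,\varphi^t_{sf_1-f_s}.
\]
It ends at $\varphi_{(j+s)f_1}$, its Hamiltonian is at most $2\delta$, and it depends smoothly on $j+s\in[0,\infty)$.
\end{proof}

\begin{proposition}\label{prop:basic}
There is a constant $C_1$, independent of $m$, such that the following holds. For $k,L\ge1$ with $k+L\le J$, and for $1\le j\le m$, put
\[
f_{k,j}=\sum_{i\ne j}\Big(\chi_{k+1}(z_j)\big(1-\chi_{k+L}(z_i)\big)-C_1\Omega_{k+L}(z_i)\Big)-C_12^L\,\Omega_{k-1}(z_j).
\]
Then $\ell(Tf_{k,j})\le C_1m2^{-k}$ for all $T\ge0$.
\end{proposition}
\begin{proof}
The edges of the unit square form a wedge of two circles in $\T$. A neighbourhood of this wedge immerses in the plane, so there are functions $u,v$ on $\T$ with $\{u,v\}>0$ along it. Multiply them by a small constant. Then the functions $E_t$ of \eqref{eq:E}, $t\in[0,1]$, satisfy $E_t\ge c_0>0$ on a fixed neighbourhood of the wedge.

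Put $l=k+L$. Since $\mu$ is small, $E_t\circ\pi_l\ge c_0$ on the support of $1-\chi_l$. So Lemma \ref{lem:sandwich} gives a universal $\Lambda$ with
\begin{equation}\label{eq:lower}
E_t\circ\pi_l\ge c_0(1-\chi_l)-\Lambda\Omega_l+\Haar(E_t\circ\pi_l).
\end{equation}
Let $\chi=\sum\chi_{Q'}(z_j)$, summed over the cells $Q$ of level $k-1$. Let $a_s$ and $b_s$ be the flows of
\[
2^{-l}\chi\sum\nolimits_{i\ne j}u(\pi_lz_i)\qquad\text{and}\qquad 2^{-l}\chi\sum\nolimits_{i\ne j}v(\pi_lz_i).
\]
We bound $[a_s,b_s]$ from both sides.

\emph{Lower bound.} Both flows preserve $\chi$. On $z_i$, $i\ne j$, they cover the flows of $u$ and $v$ for time $s\chi$ under $\pi_l$. By \eqref{eq:E}, the isotopy $s\mapsto[a_s,b_s]$ is generated by
\[
2^{-l}s\chi^2\sum\nolimits_{i\ne j}E_{s\chi}(\pi_lz_i).
\]
Substituting \eqref{eq:lower}, we bound this below by a function $e_s\in\cA$. It satisfies $|e_s|\le Cm2^{-l}$ and
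\begin{equation}\label{eq:mean}
\int_0^1e_s\,ds=2^{-l-1}\chi^2\sum_{i\ne j}\big(c_0(1-\chi_l)-\Lambda\Omega_l\big)(z_i)+(\text{a Haar function of level}\ge l).
\end{equation}

\emph{Upper bound.} Let $\psi^\theta$ be the flow of $h=h_{k-1}(z_j)$. Its time-one map displaces $\supp\chi$. So \eqref{eq:trick} writes $[a_s,b_s]$ as a product of four factors $g\psi^{\pm1}g^{-1}$, two of each sign, with $g\in\{a_s,\id,b_s,b_sa_s\}$.

Each such $g$ preserves $\chi$ and moves $z_j$ only where $0<\chi<1$. There we have $w_{k-1}+w_k=1$, so $\Omega_{k-1}(z_j)\ge2^{-1/2}$. Hence $|h\circ g^{-1}-h|\le2^{1-k}\Omega_{k-1}(z_j)$. Combining this with Lemma \ref{lem:sandwich} for $h_{k-1}$, we get
\[
\pm h\circ g^{-1}\le h^\pm:=\big(\pm\bar h_{k-1}\chi_{k-1}\pm\Haar h_{k-1}+C2^{-k}\Omega_{k-1}\big)(z_j)\in\cA.
\]
Note that $h^++h^-=2C2^{-k}\Omega_{k-1}(z_j)$.

\emph{Comparison.} The identity $[a_s,b_s]=\prod g\psi^{\pm\theta}g^{-1}$ holds when $\theta=1$ and also when $s=0$. Move $(s,\theta)$ smoothly from $(0,0)$ to $(0,1)$ and then to $(1,1)$. Along this route the two bounds give inequalities of paths
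\[
\varphi_{\int_0^se_t\,dt}\ \le\ [a_s,b_s]\ \le\ \varphi_{2\theta(h^++h^-)}.
\]
By Lemma \ref{lem:iterate}, the function $f'=\int_0^1e_s\,ds-2(h^++h^-)$ satisfies $\ell(Tf')\le Cm2^{-k}$ for all $T\ge0$.

Using $Q''$ in place of $Q'$ gives a second such function $f''$. The two functions $\chi^2$ add up to $\chi_k^2(z_j)$, and $\chi_{k+1}\le\chi_k^2\le1$. So by \eqref{eq:mean}, if $C_1$ is a large enough universal constant,
\[
2^{-l-1}c_0f_{k,j}\le f'+f''+(\text{a Haar function of level}\ge l).
\]
We conclude by Lemma \ref{lem:haar}, enlarging $C_1$ if necessary.
\end{proof}

\subsection{Summing over scales}
The positive part of $f_{k,j}$ has $m-1$ terms, whereas the term with the large coefficient $2^L$ occurs only once. Accordingly, we fix $L\ge4$ and then $m$ such that
\begin{equation}\label{eq:choice}
\tfrac14(L-1)\ge13C_1+1,\qquad m-1\ge13C_12^L+1.
\end{equation}
From now on constants may depend on $L$ and $m$.

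\begin{proposition}\label{prop:walls}
Given $T,\delta>0$, there is $k_0$ such that for every $k_1\ge k_0$ and all sufficiently large $J$, the function $W=\sum_{l=k_0}^{k_1}w_l(z_1)$ satisfies $\ell(TW)\le\delta$.
\end{proposition}
\begin{proof}
For $k\in\mathbb Z$ put $\lambda_k=\min\{1,2^{(k-k_0)/L},2^{(k_1-k)/L}\}$, so that $\lambda_{k\pm1}\le2^{1/L}\lambda_k$. Fix a point of $N$, and let $\kappa_1,\dots,\kappa_m$ be independent random integers, with $\kappa_i=l$ having probability $w_l(z_i)$. Put $\vartheta(t)=2^{-t/2}$ for $t\ge0$ and $\vartheta(t)=0$ for $t<0$. Then $f_{k,j}$ is the expectation of
\[
Y_{k,j}=\sum_{i\ne j}\Big(\mathbf 1[\kappa_i-L<k<\kappa_j]-C_1\vartheta(\kappa_i-k-L)\Big)-C_12^L\vartheta(\kappa_j-k+1).
\]
This expression makes sense for all $k\in\mathbb Z$ and is uniformly bounded. We estimate $\sum_{k,j}\lambda_kY_{k,j}$.

If $\kappa_i\le\kappa_j$, the range $\kappa_i-L<k<\kappa_j$ contains the $L-1$ integers just below $\kappa_i$ and also the $L-1$ integers just below $\kappa_j$. So each unordered pair $\{i,j\}$ contributes at least $\frac14(L-1)(\lambda_{\kappa_i}+\lambda_{\kappa_j})$ to the positive terms. For the negative terms, both $\sum_k\lambda_k\vartheta(\kappa-k-L)$ and $\sum_k\lambda_k\vartheta(\kappa-k+1)$ are at most $2\lambda_\kappa\sum_{t\ge0}2^{-t/4}\le13\lambda_\kappa$. By \eqref{eq:choice},
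\[
\sum_{k,j}\lambda_kY_{k,j}\ge\Big((m-1)\big(\tfrac14(L-1)-13C_1\big)-13C_12^L\Big)\sum_j\lambda_{\kappa_j}\ge\lambda_{\kappa_1}.
\]

The expectation of $\lambda_{\kappa_1}$ is at least $W$. Take $0<R<k_0$ and $J\ge k_1+R+L$, and discard the terms with $k\notin[k_0-R,k_1+R]$. We obtain the pointwise inequality
\[
W\le C2^{-R/L}+\sum_{k=k_0-R}^{k_1+R}\sum_j\lambda_kf_{k,j}.
\]
By Proposition \ref{prop:basic}, $\ell(TW)\le CT2^{-R/L}+C2^{R-k_0}$. Choose $R$ large and then $k_0$ large.
\end{proof}

Fix a smooth $\rho\ge0$ on $\T$ of mean one, supported in a small disc inside the unit square. Put $\rho_k=\rho(\pi_kz_1)$.

\begin{theorem}\label{thm:torus}
Given $T,\delta>0$, there is $k_0$ such that $d_N(T\rho_k,T\rho_{k'})\le\delta$ for all $k,k'\ge k_0$.
\end{theorem}
\begin{proof}
Lemma \ref{lem:sandwich} gives $|\rho_k-\chi_k-\Haar\rho_k|\le\Lambda\Omega_k$, and similarly for $k'$, where all functions are evaluated at $z_1$. For $k_1\ge k,k'$ we have $|\chi_k-\chi_{k'}|\le W$ and $\Omega_k\le W+2^{-(k_1-k)/2}$. Therefore
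\[
\varphi_{T\rho_k}^{-s}\varphi_{T\rho_{k'}}^s\le\varphi^s_{TG},\qquad
G=(2\Lambda+1)W+\Haar\rho_{k'}-\Haar\rho_k+\varepsilon\in\cA,
\]
where $\varepsilon\to0$ as $k_1\to\infty$. Choose $k_0$ by Proposition \ref{prop:walls} and Lemma \ref{lem:haar}. Given $k$ and $k'$, choose $k_1$, then $J$, then $\mu$. This gives $\ell(TG)\le\delta$, and we may exchange $k$ and $k'$.
\end{proof}

\subsection{Localization in a box}
\begin{lemma}\label{lem:envelope}
Let $Y$ be a symplectic manifold and $\beta\colon(1,2)\times Y\to[0,1]$ a compactly supported smooth function. For functions $H,H'$ on $N$, we have $d_{V\times Y}(r\beta H,r\beta H')\le2d_N(H,H')$.
\end{lemma}
\begin{proof}
Let $K_s$ be a lift of a path $\gamma$ on $N$, and consider the compactly supported Hamiltonian $rK_\beta$ on $V\times Y$. The function $\beta$ Poisson commutes with each $rK_s$, and its flow preserves $r$ and the projection to $N$. So the time-one map of $rK_\beta$ sends a point $p$ with $\beta(p)=s$ to $\varphi_\beta^\theta(\gamma_s(p))$, where
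\[
\theta=r\int_0^1\partial_sK_s\big(t,\varphi_{K_s}^t(p)\big)\,dt.
\]
The integral is the value at $\gamma_s(p)$ of the function on $N$ that generates $s\mapsto\gamma_s$. Thus the time-one map depends only on $\gamma$.

For $\gamma_s=\varphi_H^{-s}\varphi_{H'}^s$, the lift $s(H'-H)\circ\varphi_H^{st}$ shows that this map is $\varphi_{r\beta H}^{-1}\varphi_{r\beta H'}$. Replace $\beta$ by $\sigma\beta$ for $\sigma\in[0,1]$. Then every lift $K$ of $\gamma$ gives a lift $rK_{\sigma\beta}\le2\sup K$ of the path $\sigma\mapsto\varphi_{r\beta H}^{-\sigma}\varphi_{r\beta H'}^\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
Embed $\Pi\times[1,2]$ in some $\R^q$ by functions $x_i$, and write $r\alpha=\sum y_i\,dx_i$. Then $(x_i,y_i)$ is a symplectic embedding in $\R^{2q}$. The symplectic vector bundle $TV$ is trivial, so the normal bundle becomes trivial after $q$ is increased. By the symplectic neighbourhood theorem, there is $n_0$ such that for $n\ge n_0$ the product of $V$ with a small ball $Y_0$ is an open subset of $\R^{2n-4}$ with compact closure. Rescaling the symplectic form and the Hamiltonians by a common constant, we may assume that $V\times Y_0\subset B$.

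Choose a non-zero cut-off $\beta_0$ on $(1,2)\times Y_0$. Put $R_k=\lambda r\beta_0\rho_k$, where $\lambda\ge0$ is chosen so that $\int R_k=\int f$. The constant $\lambda$ does not depend on $k$, and the $R_k$ are uniformly bounded. They are also $C2^{-k}$-fine. Indeed, let $h$ be supported in the unit square and displace $\supp\rho$. Then $2^{-k}rh(\pi_kz_1)$, cut off outside a neighbourhood of $\supp\beta_0$, displaces $\supp R_k$.

Apply Theorem \ref{thm:torus} and Lemma \ref{lem:envelope} with $\beta=\beta_0\otimes g/T$. We get $k$ such that
\[
d(R_k\otimes g,R_{k'}\otimes g)\le\delta/5\quad\text{for all $k'\ge k$ and all $g$ with $0\le g\le T$.}
\]
By Lemma \ref{lem:tube}, there is $e$ such that $d(f\otimes g,R_k\otimes g)\le\delta/5$ for all $e$-fine $g$ with $0\le g\le T$. Now let $g,g'$ be as in the theorem. By Lemma \ref{lem:tube} with the roles of $B$ and $D$ exchanged, $d(R_{k'}\otimes g,R_{k'}\otimes g')\le\delta/5$ for large $k'$. Hence consecutive terms of
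\[
f\otimes g,\quad R_k\otimes g,\quad R_{k'}\otimes g,\quad R_{k'}\otimes g',\quad R_k\otimes g',\quad f\otimes g'
\]
are at distance at most $\delta/5$.
\end{proof}

\section{Spectral Invariants and Volume}\label{sec:construction}

In this section we construct the homeomorphism and prove Theorems \ref{thm:main} and \ref{thm:spectral}. We take $n\ge n_0$ and use the coordinates $(z,y,x)$ of Section 2.3, with $z=(z',w)\in\R^{2n-4}\times\R^2$.

\subsection{A criterion for preserving spectral invariants}
\begin{proposition}\label{prop:criterion}
Let $u$ be a homeomorphism of $\R^{2n}$. Suppose that for every $\varepsilon>0$ there are a symplectomorphism $\phi$ of $\R^{2n}$ and a finite disjoint union $Z\subset\R^2$ of closed squares of diameter less than $\varepsilon$, such that $u=\phi$ outside $\{w\in Z\}$. Then $c(H\circ u,K\circ u)=c(H,K)$ for all compactly supported continuous $H,K$.
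\end{proposition}
\begin{proof}
By (V3) and \eqref{eq:c}, it suffices to show that $c(H\circ u,H\circ\phi)$ and $c(H\circ\phi,H\circ u)$ tend to $0$ with $\varepsilon$.

Fix $\eta>0$ and a smooth compactly supported $G_0$ with $|G_0-H\circ u|\le\eta/2$. Enlarge the squares slightly to a disjoint family $Z'$. Choose a smooth map of the $w$-plane that is constant on each square of $Z'$ and moves points by at most $2\varepsilon$. Let $G$ be the composition of $G_0$ with this map. For small $\varepsilon$ we have $|G-H\circ u|\le\eta$.

Let $\chi=2\sup|H|\cdot\zeta\otimes\chi_0$. Here $\chi_0(w)$ is a cut-off supported in $Z'$ and equal to $1$ on $Z$. The cut-off $\zeta(z',y,x)$ equals $1$ near the projections of the supports of $G$, $H\circ u$ and $H\circ\phi$. Then $\chi$ Poisson commutes with each $G_t$, and $|H\circ\phi-G|\le\eta+\chi$.

An area-preserving diffeomorphism of the plane moves the squares of $Z'$ far apart, after which each can be displaced in its own neighbourhood with energy $O(\varepsilon^2)$. So $c(\chi)=O(\varepsilon^2)$ by (V4). Now \eqref{eq:c} gives
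\begin{align*}
c(H\circ\phi,G)&\le c(H\circ\phi,G+\chi)+c(G+\chi,G)\le\eta+c(\chi),\\
c(G,H\circ\phi)&\le c(G,G-\chi)+c(G-\chi,H\circ\phi)\le c(\chi)+\eta.
\end{align*}
Since $|G-H\circ u|\le\eta$ and $\eta$ is arbitrary, the claim follows.
\end{proof}

\subsection{Blocks and their refinement}
\begin{definition}\label{def:block}
A \emph{block} consists of an open box $P=B\times D\times I$ in the coordinates $(z',w,y)$, with $D$ a square, of numbers $0<\delta\le1/10$ and $0<a\le2$, and of a function
\[
F=f(z')g(w)\xi(y)\in C_c^\infty(P),\qquad 0\le f,g\le1,\quad 0\le\xi\le a.
\]
We require the following.
\begin{enumerate}
\item We have $f=1$ on an open box, $g=1$ on a finite disjoint union of open squares, and $\xi=a$ on an open interval. The product of these sets, called the \emph{plateau}, has volume at least $(1-\delta/100)\vol P$.
\item Fix a compact interval $I^*\subset I$ to the right of $\supp\xi$, and let $\delta^*$ be given by Lemma \ref{lem:suspend} for $I^*$ and $\eta=\delta/10$. Put $A=\int\xi$, and let $e$ be given by Theorem \ref{thm:scale} for the function $Af$, the bound $T=2$ and the accuracy $\delta^*/3$. Then $g$ is $e$-fine.
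\end{enumerate}
The \emph{tube} of the block is $P\times(0,\infty)$, and its \emph{core} is $E=\overline P\times[0,2\delta]$. Its \emph{model} is the homeomorphism
\[
M(z,y,x)=\big(z,y,x+\lambda(x)F(z,y)\big),
\]
where $\lambda$ is $0$ for $x\le0$, is $1$ for $x\ge\delta/2$, and is linear in between. We also allow translates of blocks in $\R^{2n}$.
\end{definition}

The model is the identity outside the tube. It maps the core onto $\{0\le x\le2\delta+F\}$ over $\overline P$, which has volume at least $\int F$.

Blocks exist for any $P,\delta,a$. First choose $f$, $\xi$ and a profile on the unit square, all with large plateaus. Then cut $D$ into $(2j)^2$ equal squares and let $g$ be a rescaled copy of the profile on each. Condition (2) holds for large $j$, and $\int g$ does not depend on $j$.

\begin{proposition}\label{prop:refine}
Given a block with $a\le3/2$ and a number $\varrho>0$, there are a symplectomorphism $\sigma$ equal to the identity outside the tube, and a finite family of at least two translates $(P_v,\delta',a',F_v)$ of a single block, based at height $\delta/4$, with the following properties.
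\begin{enumerate}
\item The $P_v$ form a product of three families of boxes in the coordinates $z'$, $w$ and $y$. Each family has pairwise disjoint closures, and $\overline{P_v}\subset P$. Moreover,
\[
\delta'\le\delta/8,\qquad a'\le a+\delta/4,\qquad \sum\nolimits_v\int F_v=\int F,\qquad \diam E_v\le\varrho.
\]
\item Each $\sigma M_v(E_v)$ lies in $M(E)$ and has diameter at most $\varrho$.
\item The homeomorphism $\theta=M^{-1}\sigma\prod_vM_v$ is the identity outside the tube, changes heights by at most $2\delta$, and maps $\overline P\times[0,5\delta/4]$ into $E$. On $\{x\ge\delta\}$ it commutes with $\tau$ and preserves each slice $\overline{P_v}\times\{x\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the small blocks.} Choose a product family of small congruent boxes $P_v$ with disjoint closures in the plateau and with total volume at least $(1-\delta/50)\vol P$. We take the $w$-factors to be squares and the number of $y$-intervals to be a large perfect square $q^2$. Choose $\delta'\le\delta/8$ small.

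Next choose the profiles of the small block as above, leaving the integer $j$ undetermined. Define $a'$ by the condition that $F'=\sum_vF_v$ have the same integral as $F$. The small plateaus have total volume at least $(1-\delta/40)\vol P$, so $a'\le a/(1-\delta/40)\le a+\delta/4$. In particular,
\begin{equation}\label{eq:nested}
F'\le F+\delta/4.
\end{equation}

The function $F'$ is again a product $f'(z')g'(w)\xi'(y)$, with $0\le f',g'\le1$. Put $A'=\int\xi'$ and $\nu=\int g/\int g'\le2$. None of $a',f',A',\nu$ depends on $j$, and $\int\nu Af=\int A'f'$. Now take $j$ so large that three conditions hold. First, the small block satisfies Definition \ref{def:block}(2). Second, $g'$ is $e$-fine for the constant $e$ of the given block, so that
\[
d_{B\times D}(Af\otimes g,Af\otimes\nu g')\le\delta^*/3.
\]
Third, Lemma \ref{lem:tube} gives
\[
d_{B\times D}(\nu Af\otimes g',A'f'\otimes g')\le\delta^*/3.
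\]
Then Lemma \ref{lem:suspend} applies to $\gamma_s=\varphi^{-s}_{A'f'\otimes g'}\varphi^s_{Af\otimes g}$. It gives an isotopy $\epsilon_s$ that changes heights by at most $\delta/10$.

\emph{Step 2: joining the small tubes to the large one.} The isotopies $\Psi_{sF'}$ and $\Psi_{sF}\epsilon_s^{-1}$ agree outside $P\times\R$. Indeed, both are the identity unless $z\in B\times D$ and $y$ is not to the left of $I$, and both equal $\varphi^s_{A'f'\otimes g'}\times\id$ to the right of $I^*$. By \eqref{eq:nested},
\[
\Psi_{sF'}\{x\le\delta/2\}\subset\{x-sF\le3\delta/4\},\qquad
\Psi_{sF}\epsilon_s^{-1}\{x\ge\delta\}\subset\{x-sF\ge9\delta/10\}.
\]
Patch the two generating Hamiltonians by a cut-off function of $x-sF$. At $s=1$ we obtain a symplectomorphism $\Gamma$ equal to $\Psi_{F'}$ on $\{x\le\delta/2\}$ and outside $P\times\R$, and equal to $\Psi_F\epsilon_1^{-1}$ on $\{x\ge\delta\}$. Thus $\Gamma\Psi_{F'}^{-1}$ is the identity outside the tube. It is also the identity on $\{x\le F'+\delta/2\}$, which contains each $M_v(E_v)$.

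\emph{Step 3: coiling.} Let $I_0$ be the $y$-interval of the plateau and $\mathcal R=I_0\times(0,a+9\delta/10)$. The set $M_v(E_v)$ projects in the $(y,x)$-plane into the rectangle $\overline{I_v}\times[\delta/4,a+3\delta/4]$, where $I_v$ is the $y$-factor of $P_v$. These are $q^2$ disjoint congruent closed rectangles in $\mathcal R$.

Cut $\mathcal R$ into $q\times q$ congruent pieces. Each piece has larger area than each of the thin rectangles. Any two finite families of disjoint closed discs in $\mathcal R$ with matching areas are related by a compactly supported Hamiltonian diffeomorphism. So there is one that moves each thin rectangle into its own piece. Multiply its Hamiltonian by a cut-off in $z$, supported in the $z$-factor of the plateau and equal to $1$ near the $z$-factors of all $\overline{P_v}$. The time-one map $\kappa$ is supported in $\{0<x<F+9\delta/10\}$ over $P$, and this set lies in $M(E)$. Put
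\[
\sigma=\kappa\,\Gamma\,\Psi_{F'}^{-1}.
\]
Then $\sigma M_v(E_v)=\kappa M_v(E_v)$. So (1) and (2) hold, provided that in Step 1 the boxes and $\delta'$ were small enough and $q$ was large enough. These requirements depend only on $\varrho$ and the given block.

\emph{Step 4: the map $\theta$.} Let $S(z,y,x)=(z,y,x+F)$ and $\Delta(z,y,x)=(\varphi_F^y(z),y,x)$, so that $\Psi_F=S\Delta$. Define $S'$ and $\Delta'$ from $F'$ in the same way. On $\{x\ge\delta\}$ we have $\prod M_v=S'$, and hence
\[
\Gamma\Psi_{F'}^{-1}\prod\nolimits_v M_v=\Gamma\Delta'^{-1}=S\Delta\epsilon_1^{-1}\Delta'^{-1}.
\]
The image of $\{x\ge\delta\}$ under this map lies in $\{x\ge F+9\delta/10\}$, where $\kappa=\id$ and $M^{-1}=S^{-1}$. Therefore
\begin{equation}\label{eq:theta}
\theta=\Delta\,\epsilon_1^{-1}\Delta'^{-1}\quad\text{on }\{x\ge\delta\}.
\end{equation}
The right side is a homeomorphism of $\R^{2n}$ that commutes with $\tau$ and changes heights by at most $\delta/10$. Since $\theta$ is the identity outside the tube, it follows that $\theta$ maps $\overline P\times[0,\delta]$ into $\overline P\times[0,11\delta/10]$. This gives the first three assertions of (3).

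Finally, consider a slice $\overline{P_v}\times\{x\}$. The map $\Delta'$ preserves it, because $f'\otimes g'$ is supported in the interiors of the disjoint $z$-boxes. On the slice, $\epsilon_1$ is the identity because $I_v$ is to the left of $I^*$, and $\Delta$ is the identity because $f\otimes g$ is locally constant there. By \eqref{eq:theta}, $\theta$ preserves the slice.
\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:spectral}]
Start with a block of generation $0$ with $\delta_0=1/10$, $a=1$ and function $F_0$. We apply Proposition \ref{prop:refine} repeatedly. The blocks of generation $k$ are translates of one another, and we refine them all in the same way, with a number $\varrho_k\le2^{-k}$ chosen below. Since $\delta_{k+1}\le\delta_k/8$, the amplitudes stay below $3/2$.

Let $\mathbf M_k$, $\boldsymbol\sigma_k$ and $\boldsymbol\theta_k$ be the products of the maps $M$, $\sigma$ and $\theta$ over the blocks of generation $k$, whose tubes are disjoint. Let $C_k$ be the union of their cores, so that $C_{k+1}\subset C_k$. Put
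\[
\phi_k=\boldsymbol\sigma_0\cdots\boldsymbol\sigma_{k-1},\qquad u_k=\phi_k\mathbf M_k,\qquad\text{so that}\quad u_{k+1}=u_k\boldsymbol\theta_k.
\]
Each $\phi_k$ is a symplectomorphism. The $\boldsymbol\theta_k$ commute with $\tau$ on $\{x\ge1\}$, and together they change heights by less than $1$. So each $u_k$ commutes with $\tau$ on $\{x\ge2\}$. It is also the identity outside the first tube, and hence it is uniformly continuous.

Choose $\varrho_k$ so small that $u_k$, and the restriction of $\phi_k$ to $\mathbf M_k(C_k)$, send sets of diameter at most $\varrho_k$ to sets of diameter at most $2^{-k-1}$. By Proposition \ref{prop:refine}(2),
\begin{equation}\label{eq:cores}
u_{k+1}(C_{k+1})\subset u_k(C_k),\qquad \diam u_k(E)\le2^{-k}\ \text{ for each core $E$ of generation $k\ge1$.}
\end{equation}

\emph{Convergence.} For $k\ge1$, the map $\boldsymbol\theta_k$ moves points by at most the diameter of a core of generation $k$, which is at most $2^{1-k}$. So the inverses $u_k^{-1}$ converge uniformly.

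For the maps themselves, let $k\ge1$ and suppose that $p'=\boldsymbol\theta_{k+1}(p)$ differs from $p$. Then $p$ and $p'$ lie in one tube of generation $k+1$, and their heights differ by at most $2\delta_{k+1}\le\delta_k/4$. Measure heights from the base of the parent block of this tube. There are two cases.
\begin{itemize}
\item One of the two points has height less than $\delta_k$. Then both have height at most $5\delta_k/4$. So $\boldsymbol\theta_k$ maps both into the core of the parent, and by \eqref{eq:cores} their images under $u_{k+1}$ are within $2^{-k}$.
\item Both points have height at least $\delta_k$. Then $\boldsymbol\theta_k$ keeps them in their slices. So $\boldsymbol\theta_k(p)$ and $\boldsymbol\theta_k(p')$ are within $\varrho_k$, and the images of $p$ and $p'$ under $u_{k+1}$ are within $2^{-k-1}$.
\end{itemize}
Since $u_{k+2}(p)=u_{k+1}(p')$, we get $|u_{k+2}-u_{k+1}|\le2^{-k}$ everywhere. Thus $u_k$ and $u_k^{-1}$ both converge uniformly, and the limit $u_\infty$ is a homeomorphism.

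\emph{Spectral invariants.} Outside the tubes of generation $k$, the maps $\mathbf M_k$ and $\boldsymbol\theta_j$ with $j\ge k$ are the identity. So $u_\infty=\phi_k$ there. The closures of the $w$-factors of these tubes form a finite disjoint union of squares of diameter at most $2^{1-k}$. By Proposition \ref{prop:criterion}, $u_\infty$ preserves $c(\cdot,\cdot)$.

\emph{Volume.} The set $C=\bigcap C_k$ is a Cantor set. It has measure zero, because the cores of generation $k$ have disjoint cross-sections and thickness $2\delta_k$. On the other hand, $\phi_k$ preserves volume, and refinement preserves the total integral of the functions $F$. Hence
\[
\vol u_k(C_k)=\vol\mathbf M_k(C_k)\ge\int F_0>0\quad\text{for all }k.
\]
By \eqref{eq:cores}, the compact sets $u_k(C_k)$ decrease, so their intersection has measure at least $\int F_0$. If $p$ lies in this intersection, then $u_k^{-1}(p)\in C_k$ for all $k$, and so $u_\infty^{-1}(p)\in C$. Therefore $\vol u_\infty(C)\ge\int F_0$.

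\emph{Compact support.} The map $u_\infty$ is the identity outside the first tube, has bounded displacement, and commutes with $\tau$ on $\{x\ge2\}$. So
\[
u=u_\infty\,\tau\,u_\infty^{-1}\tau^{-1}
\]
is compactly supported. It preserves $c(\cdot,\cdot)$, since each factor does. It agrees with $u_\infty$ on $\{x\le1\}$, which contains $C$, so $\vol u(C)>0$.

It remains to check the capacity. By \eqref{eq:c}, $c(U)$ is also the supremum of $c(H,0)$ over all continuous $H$ with compact support in $U$. The map $H\mapsto H\circ u$ is a bijection from those for $u(U)$ to those for $U$. Hence $c(u(U))=c(U)$, which proves both theorems.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:measure}]
A homeomorphism that is locally a uniform limit of volume-preserving embeddings preserves Lebesgue measure, and $u$ does not. Translations preserve the capacity, so an invariant Radon measure is a multiple of Lebesgue measure. Invariance under $u$ forces the multiple to be zero.
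\end{proof}

\end{document}
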